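# The classification of Riemannian geodesic orbit nilmanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nikolayevsky classified the geodesic orbit metrics on nilpotent Lie groups associated with graphs, and Nikolayevsky and Ziller classified them on non-singular two-step groups. We classify all left-invariant Riemannian geodesic orbit metrics on all simply connected nilpotent Lie groups. Each is built from a representation of a compact Lie algebra and from blocks of seven explicit types.

## 1. Introduction and results

A Riemannian manifold is *geodesic orbit* (GO) if every geodesic is an orbit of a one-parameter group of isometries. A *nilmanifold* is a simply connected nilpotent Lie group with a left-invariant Riemannian metric. Gordon [G, Theorem 2.2] proved that a GO nilmanifold is at most two-step.

Let $\mathfrak n$ be a metric Lie algebra of step at most two, and put $\mathfrak a=[\mathfrak n,\mathfrak n]^\perp$. The formula $\langle J_zX,Y\rangle=\langle z,[X,Y]\rangle$ identifies $[\mathfrak n,\mathfrak n]$ with a subspace $V\subset\mathfrak{so}(\mathfrak a)$ carrying an inner product $(\cdot,\cdot)$. Conversely, every such pair $(V,(\cdot,\cdot))$ defines a nilmanifold. Put
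$$\mathfrak k=\{D\in\mathfrak{so}(\mathfrak a): [D,V]\subset V,\ \operatorname{ad}_D|_V\text{ is skew for }(\cdot,\cdot)\}.$$
By [G, Theorem 2.10], the nilmanifold is GO if and only if
$$\text{for all } Z\in V,\ X\in\mathfrak a\text{ there is }D\in\mathfrak k\text{ with }[D,Z]=0,\ DX=ZX.\tag{GO}$$
By [G, Theorem 2.5], it is naturally reductive if and only if $V$ is a subalgebra and $(\cdot,\cdot)$ is ad-invariant.

### Previous results

Beyond the naturally reductive case, classifications were known under additional hypotheses.

* Riehm [R] and Lauret [L] treated H-type and modified H-type groups.
* Nikolayevsky [N] treated groups associated with graphs. Such a nilmanifold is GO if and only if it is naturally reductive, if and only if the graph is a disjoint union of complete graphs and the metric is semi-standard.
* Nikolayevsky and Ziller [NZ] treated the *non-singular* case, where every nonzero element of $V$ is invertible. They also classified the *centralizer type* of Nikonorov [Nk], where $D$ in (GO) can be chosen to commute with $V$.

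Further examples come from Tamaru's construction [T] and from commutative nilmanifolds [V]. The theorem below needs no additional hypothesis.

### The construction

Let $\mathfrak{sp}(n)$ act on $\mathbb H^n$ from the left, and write $R_qx=xq$. Let $\mathrm{Herm}_0$ be the space of traceless Hermitian quaternionic $n\times n$ matrices. Let $\Lambda_n\cong\Lambda^2\mathbb C^n$ be the space of operators $x\mapsto A\bar x$ on $\mathbb C^n$ with $A^t=-A$. Let $\Lambda_4'\subset\Lambda_4$ be the six-dimensional $\mathfrak{su}(4)$-submodule defined by $A_{34}=\bar A_{12}$, $A_{42}=\bar A_{13}$, $A_{23}=\bar A_{14}$.

A *block* is a Euclidean space together with spaces $\mathfrak f,M,E$ of skew operators, as in the following table.

| type | space | $\mathfrak f$ | $M$ | $E$ |
|---|---|---|---|---|
| Q | $\mathbb H^n$, $n\ge1$ | $\mathfrak{sp}(n)$ | $0$ | $R_{\operatorname{Im}\mathbb H}$ |
| T | $\mathbb H^n$, $n\ge1$ | $\mathfrak{sp}(n)$ | $0$ | $0$ |
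| Sp | $\mathbb H^n$, $n\ge2$ | $\mathfrak{sp}(n)$ | $\{SR_i:S\in\mathrm{Herm}_0\}$ | $R_{\operatorname{Im}\mathbb H}$ |
| SU | $\mathbb C^n$, $n\ge3$ | $\mathfrak{su}(n)$ | $\Lambda_n$ | $\mathbb Ri$ |
| SU′ | $\mathbb C^4$ | $\mathfrak{su}(4)$ | $\Lambda_4'$ | $\mathbb Ri$ |
| G | $\mathbb R^7\otimes\mathbb R^d$, $d=1,2$ | $\mathfrak g_2\otimes1$ | $\mathfrak g_2^\perp\otimes 1$ | $0$ |
| Spin | $\mathbb R^8\otimes\mathbb R^d$, $d=1,2,3$ | $\mathfrak{spin}(7)\otimes1$ | $\mathfrak{spin}(7)^\perp\otimes1$ | $0$ |

The orthogonal complements are taken in $\mathfrak{so}(7)$ and $\mathfrak{so}(8)$. Both have dimension seven.

Choose the following data. Operators on a summand are always extended by zero.

1. An orthogonal decomposition $\mathfrak a=\mathfrak a_0\oplus\bigoplus_b\mathfrak a_b$, where $\mathfrak a_0$ is arbitrary and each $(\mathfrak a_b,\mathfrak f_b,M_b,E_b)$ is a block.
2. Any subalgebra
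$$\mathfrak r\oplus\mathfrak t\ \subset\ \mathfrak{so}(\mathfrak a_0)\oplus\bigoplus_{b\text{ of type G, Spin}}1\otimes\mathfrak{so}(d_b),$$
with semisimple part $\mathfrak r$ and centre $\mathfrak t$.
3. For each block of type T, a surjective homomorphism $\varphi_b:\mathfrak r\to R_{\operatorname{Im}\mathbb H}\subset\mathfrak{so}(\mathfrak a_b)$ and a real number $c_b\neq0$.
4. Any linear subspace $V_0\subset\mathfrak t\oplus\bigoplus_bE_b$.

For $A\in\mathfrak r$ put $\tau(A)=A+\sum_{b\text{ of type T}}c_b\varphi_b(A)$, and define
$$V=\tau(\mathfrak r)\oplus\bigoplus_bM_b\oplus V_0.\tag{1}$$
Call an inner product on $V$ *admissible* if the summands in (1) are mutually orthogonal, its pull-back to $\mathfrak r$ is ad-invariant, and its restriction to each $M_b$ is $\mathfrak f_b$-invariant. There is no condition on $V_0$. On $M_b$ the inner product is a multiple of the trace form, except in type SU with $n=4$, where there are three parameters.

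**Theorem.** *A nilmanifold is geodesic orbit if and only if it is at most two-step, $V$ has the form* (1), *and the inner product on $V$ is admissible.*

The data need not be unique. For instance, a block of type T with $c_b=1$ can be absorbed into $\mathfrak a_0$.

**Corollary 1.** *The nilmanifold defined by* (1) *is naturally reductive if and only if all blocks have type* Q *or* T, *all $c_b=1$, and $V_0$ is a subalgebra with an ad-invariant inner product.*

**Corollary 2.** *If $V$ is spanned by operators of rank two, then a GO metric is naturally reductive. This hypothesis depends only on the Lie algebra and holds for every algebra associated with a graph.*

In Section 7 we recover the whole theorem of [N] from Corollary 2.

What is new is the general construction (1) and the proof that it is exhaustive. I do not claim the individual blocks as new; compare [R, T, V, NZ]. Type Q underlies the centralizer type. Type T with $\mathfrak r=\mathfrak{so}(3)$ appears in [NZ, Theorem 1(c)(ii)]. The families of dimensions 14 and 15 in [NZ] consist of one block of type Sp with $n=2$ and $\dim V_0=1,2$.

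The use of Onishchik's factorizations to compare groups with the same orbits follows Yakimova [Y] and Solomon [S]. Lemma 6 extends the arguments with generic elements in [N] and [NZ].

## 2. Results used

We use three classical classifications. Modules are real. A subalgebra $\mathfrak h\subset\mathfrak{so}(W)$ is called *transitive* if $\mathfrak hx=x^\perp$ for all $x\ne0$.

**(A) Montgomery–Samelson, Borel** (see [B, 7.13]). If $\dim W\geq5$, every proper transitive subalgebra of $\mathfrak{so}(W)$ has the form $\mathfrak f\oplus\mathfrak e$. Here $(\mathfrak f,W)$ is in the following table, and $\mathfrak e$ is a subalgebra of the centralizer $E$ of $\mathfrak f$ in $\mathfrak{so}(W)$.

| $\mathfrak f$ | $W$ | $E$ | $\widehat M$ |
|---|---|---|---|
| $\mathfrak{su}(n)$, $n\ge3$ | $\mathbb C^n$ | $\mathbb Ri$ | $\Lambda_n$ |
| $\mathfrak{sp}(n)$, $n\ge2$ | $\mathbb H^n$ | $R_{\operatorname{Im}\mathbb H}$ | $\mathrm{Herm}_0\otimes R_{\operatorname{Im}\mathbb H}$ |
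| $\mathfrak g_2$ | $\mathbb R^7$ | $0$ | $\mathbb R^7$ |
| $\mathfrak{spin}(7)$ | $\mathbb R^8$ | $0$ | $\mathbb R^7$ |
| $\mathfrak{spin}(9)$ | $\mathbb R^{16}$ | $0$ | $\Lambda^3\mathbb R^9$ |

The last column records the standard decomposition of $\mathfrak f$-modules
$$\mathfrak{so}(W)=\mathfrak f\oplus E\oplus\widehat M.\tag{2}$$
No two of these three summands have a common irreducible constituent. For every nonzero submodule $M\subset\widehat M$ we have
$$\mathfrak f\subset[M,M].\tag{3}$$
Indeed, $[\mathfrak f,M]=M$, so by invariance of the trace form the submodule $[M,M]$ is not orthogonal to $\mathfrak f$, and $\mathfrak f$ has multiplicity one in (2).

**(B) Onishchik** [O]. Suppose a compact simple Lie algebra $\mathfrak s$ is the sum of two proper subalgebras. Then $\mathfrak s$ is $\mathfrak{su}(2n)$ with $n\ge2$, or $\mathfrak{so}(7)$, or $\mathfrak{so}(2n)$ with $n\ge4$. Each of the two subalgebras has a simple ideal of rank at least two. For $\mathfrak s=\mathfrak{so}(10)$ these ideals are $\mathfrak{so}(9)$ and $\mathfrak{su}(5)$.

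**(C) Hsiang–Hsiang** [HH]. Let $\mathfrak s$ be one of the algebras in (B). The nontrivial irreducible modules whose principal isotropy algebra has a simple ideal of rank at least two are
$$(\mathfrak{su}(2n),\mathbb C^{2n}),\ (\mathfrak{su}(4),\mathbb R^6),\ (\mathfrak{so}(7),\mathbb R^7),\ (\mathfrak{so}(7),\mathbb R^8),\ (\mathfrak{so}(2n),\mathbb R^{2n}),\ (\mathfrak{so}(8),\mathbb R^8_\pm)\tag{4}$$
and $(\mathfrak{so}(10),\mathbb C^{16})$. The last has principal isotropy algebra $\mathfrak{su}(4)$. The modules (4) are transitive and of real or complex type.

## 3. The construction gives GO nilmanifolds

For $A\in\mathfrak r$ put $\tilde A=A+\sum_{b\text{ of type T}}\varphi_b(A)$. Let $\mathfrak f_b^+=\mathfrak u(n)$ in type SU with $n$ odd, and $\mathfrak f_b^+=\mathfrak f_b$ otherwise.

We have $[\tilde A,\tau(A')]=\tau([A,A'])$, and $\tilde A$ commutes with the other summands of (1). The algebra $\mathfrak t$ commutes with $V$. The algebra $\mathfrak f_b^+$ preserves $M_b$ and its inner product, and commutes with the other summands. So all these operators lie in $\mathfrak k$.

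Let $Z\in V$ and $X=X_0+\sum X_b\in\mathfrak a$. Write
$$Z=\tilde A+Y+\sum_b(Z_b+e_b),\qquad A\in\mathfrak r,\ Y\in\mathfrak t,\ Z_b\in M_b.$$
Here $e_b=(c_b-1)\varphi_b(A)$ in type T, and $e_b\in E_b$ otherwise. It suffices to find $D_b\in\mathfrak f_b^+$ with
$$[D_b,Z_b]=0,\qquad D_bX_b=(Z_b+e_b)X_b,$$
since then $D=\tilde A+Y+\sum D_b$ satisfies (GO).

*Types Q, T, Sp.* We have $Z_b=SR_i$, possibly with $S=0$. Diagonalize $S$ by $\mathrm{Sp}(n)$. The skew operator $Z_b+e_b$ preserves every coordinate line $\mathbb H$. The diagonal subalgebra $\mathfrak{sp}(1)^n$ commutes with $Z_b$, and each factor is transitive on its line. Choose $D_b$ factor by factor.

*Types SU, SU′.* By the unitary normal form of a complex skew matrix, $\mathbb C^n$ is an orthogonal sum of planes $\mathbb C^2$ on which $Z_b(x_1,x_2)=\lambda(\bar x_2,-\bar x_1)$, with $\lambda$ depending on the plane. If $n$ is odd there is one further line, on which $Z_b=0$. The operator $Z_b+e_b$ preserves these summands. The algebra $\mathfrak{su}(2)$ of each plane and the algebra $\mathfrak u(1)$ of the line commute with $Z_b$ and are transitive on their summands. Again choose $D_b$ factor by factor.

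*Types G, Spin.* If $Z_b=0$, take $D_b=0$. Otherwise the centralizer of $Z_b$ in $\mathfrak f_b$ is $\mathfrak{su}(m)$, with $m=3$ and $\mathbb R^7=\mathbb C^3\oplus\mathbb R$, or with $m=4$ and $\mathbb R^8=\mathbb C^4$. By Schur's lemma, $Z_b$ is $\lambda i$ on $\mathbb C^m$ and zero on its complement. The vector $X_b$ consists of $d\le m-1$ vectors. Let $p$ be the projection onto a complex line in $\mathbb C^m$ orthogonal to all of them. Then $D_b=\lambda i(1-mp)\in\mathfrak{su}(m)$ works.

This proves the "if" part of the Theorem.

## 4. Consequences of the GO condition

In Sections 4–6 we assume (GO). Let $\mathfrak l$ be the Lie algebra generated by $V$, and put $\mathfrak g=\mathfrak k+\mathfrak l$. This is a subalgebra of $\mathfrak{so}(\mathfrak a)$ with ideal $\mathfrak l$.

For an ideal $\mathfrak p\subset\mathfrak g$, let $\pi_{\mathfrak p}:\mathfrak g\to\mathfrak p$ be the orthogonal projection for the trace form. It is a homomorphism, and $B-\pi_{\mathfrak p}B$ commutes with $\mathfrak p$. The complement of $\mathfrak l$ in $\mathfrak g$ commutes with $V$, so it lies in $\mathfrak k$. Hence
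$$\pi_{\mathfrak l}\mathfrak k=\mathfrak k\cap\mathfrak l.\tag{5}$$
We write $\mathfrak k_Z$ for the centralizer of $Z$ in $\mathfrak k$.

**Lemma 1.**

(a) *For all $X\in\mathfrak a$ we have $\mathfrak gX=\mathfrak kX$.*

(b) *Let $T$ be a symmetric and $Z$ a skew operator on a Euclidean space. Suppose that for every $X$ there is a skew $D$ with $[D,T]=0$ and $DX=ZX$. Then $[Z,T]=0$.*

(c) *Let $V=V'\oplus V''$ as $\mathfrak k$-modules, and let $Z'\in V'$. Every symmetric operator commuting with $\mathfrak k_{Z'}$ commutes with $V''$.*

*Proof.* (a) The algebra $\mathfrak k$ is the Lie algebra of the compact group of orthogonal maps normalizing $V$ and preserving its inner product. The linear vector fields tangent to all orbits of this group form a Lie algebra. It contains $\mathfrak k$, and it contains $V$ by (GO).

(b) Since $TD$ is skew, $\langle TZX,X\rangle=\langle TDX,X\rangle=0$. So $TZ$ is skew, which means $TZ=ZT$.

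(c) Let $Z''\in V''$. Apply (GO) to $(Z'+Z'',X)$ and to $(Z',X)$, obtaining $D_1$ and $D_2$. As the sum is direct, $D_1$ commutes with $Z'$. So $D_1-D_2\in\mathfrak k_{Z'}$ and $(D_1-D_2)X=Z''X$. Now apply (b). ∎

Fix an ideal $\mathfrak p\subset\mathfrak g$. Decompose $\mathfrak a=\bigoplus_jW_j^{\oplus m_j}$ orthogonally, where the $W_j$ are pairwise non-isomorphic irreducible $\mathfrak p$-modules. Put $F_j=\operatorname{End}_{\mathfrak p}W_j$, which is $\mathbb R$, $\mathbb C$ or $\mathbb H$. By Wedderburn's theorem, the unital associative algebra generated by $\mathfrak p$ is
$$\mathcal A\cong\bigoplus_j\operatorname{End}_{F_j}W_j.$$
It is closed under transposition. Let $\mathcal S$ be its symmetric part. Let $P(X)\in\mathcal S$ be the orthogonal projection of $XX^t\in\operatorname{End}\mathfrak a$ to $\mathcal A$.

**Lemma 2.** *The operators $P(X)$ span $\mathcal S$. If $B\in\mathfrak g$ and $BX=0$, then $[\pi_{\mathfrak p}B,P(X)]=0$.*

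*Proof.* If $T\in\mathcal S$ is orthogonal to all $P(X)$, then $\langle TX,X\rangle=0$ for all $X$, so $T=0$. The map $\operatorname{ad}_B$ is skew on $\operatorname{End}\mathfrak a$ and preserves $\mathcal A$, so it commutes with the projection to $\mathcal A$. It kills $XX^t$, and on $\mathcal A$ it equals $\operatorname{ad}_{\pi_{\mathfrak p}B}$. ∎

**Lemma 3.** *In each $W_j$ choose at most $m_j$ mutually orthogonal $F_j$-lines.*

(a) *For every $B\in\mathfrak p$ there is $D\in\pi_{\mathfrak p}\mathfrak k$ such that $B-D$ preserves all the chosen lines.*

(b) *If $B\in\pi_{\mathfrak p}V$, then $D$ can be chosen to commute with $B$.*

*Proof.* Choose vectors of distinct nonzero lengths spanning the lines. Place them in distinct copies of the $W_j$, and let $X$ be their sum.

Let $p$ be the orthogonal projection of $W_j$ onto $F_jx$, where $|x|=1$. For $F_j$-linear $T$ we have $\operatorname{tr}(Tp)=\dim_{\mathbb R}F_j\cdot\langle Tx,x\rangle$. Hence the $j$-th component of $P(X)$ is a combination of the projections onto the chosen lines, with distinct positive coefficients. So any element of $\mathfrak p$ commuting with $P(X)$ preserves these lines.

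Part (a) now follows from Lemmas 1(a) and 2. For (b), lift $B$ to $V$ and use (GO) and Lemma 2. ∎

A skew operator preserving the line $Fx$ maps $x$ into $(\operatorname{Im}F)x$. In particular, it kills $x$ when $F=\mathbb R$.

**Lemma 4.** *Let $W,W'\subset\mathfrak a$ be non-isomorphic irreducible $\mathfrak p$-modules of dimension greater than four. Suppose they are irreducible and isomorphic as modules over an ideal $\tilde{\mathfrak f}\subset\mathfrak k$, acting through $\pi_{\mathfrak p}$. Then $\mathfrak p$ is not transitive on the product of their unit spheres.*

*Proof.* Let $\iota:W\to W'$ be an isometric $\tilde{\mathfrak f}$-isomorphism, and put $K=\operatorname{End}_{\tilde{\mathfrak f}}W$. Take a unit vector $x\in W$ and a nonzero $u\in W$ with $u\perp Kx$. Transitivity would give $B\in\mathfrak p$ with $Bx=u$ and $B\iota x=0$.

By Lemma 3(a), some $D\in\pi_{\mathfrak p}\mathfrak k$ satisfies $u-Dx\in Kx$ and $D\iota x\in\iota(Kx)$. Write $D=A+D'$, where $A\in\pi_{\mathfrak p}\tilde{\mathfrak f}$ and $D'$ commutes with $\pi_{\mathfrak p}\tilde{\mathfrak f}$. Then $D'$ preserves $Kx$ and $\iota(Kx)$. So $u-Ax\in Kx$ and $Ax\in Kx$. Thus $u\in Kx$, a contradiction. ∎

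## 5. Exceptional ideals

Call a simple ideal $\mathfrak s\subset\mathfrak l$ *exceptional* if $\operatorname{rank}\mathfrak s\ge2$ and $\pi_{\mathfrak s}\mathfrak k\ne\mathfrak s$. For any simple ideal $\mathfrak s$, let $\mathfrak a_{\mathfrak s}$ be the sum of the nontrivial irreducible $\mathfrak s$-submodules of $\mathfrak a$.

**Proposition 5.** *If $\mathfrak s$ is exceptional, then $\mathfrak a_{\mathfrak s}$ is a block of type* Sp, SU, SU′, G *or* Spin, *and its data $\mathfrak f,M,E$ satisfy the following.*

(a) *$\mathfrak f\subset\mathfrak s\cap\mathfrak k$, and $\pi_{\mathfrak s}\mathfrak k=\mathfrak f\oplus\mathfrak e$ with $\mathfrak e$ an abelian ideal.*

(b) *$M\subset\pi_{\mathfrak s}V\subset M\oplus E$.*

(c) *The centralizer of $\mathfrak s$ in $\mathfrak{so}(\mathfrak a_{\mathfrak s})$ is $1\otimes\mathfrak{so}(d)$ in types* G *and* Spin. *In the other types it is an abelian subalgebra of $E$.*

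*The blocks of distinct exceptional ideals are orthogonal.*

*Proof.* Put $\mathfrak h=\pi_{\mathfrak s}\mathfrak k$ and $U=\pi_{\mathfrak s}V$. Then $U$ is an $\mathfrak h$-module which generates $\mathfrak s$. Let $W\subset\mathfrak a_{\mathfrak s}$ be an irreducible $\mathfrak s$-module and put $F=\operatorname{End}_{\mathfrak s}W$. We identify $\mathfrak s$ with its image in $\mathfrak{so}(W)$. In Steps 1–5, Lemmas 3 and 4 are used with $\mathfrak p=\mathfrak s$.

**Step 1. The algebra $\mathfrak h$ has the form given in (A).**

Let $x\in W$ be a principal point for $\mathfrak s$, and let $\mathfrak q\subset\mathfrak s$ be the stabilizer of $Fx$. A simple algebra of rank at least two has no nontrivial orthogonal module of dimension at most four. So $Fx\ne W$, and $\mathfrak q$ is proper. Lemma 3(a) gives $\mathfrak s=\mathfrak h+\mathfrak q$.

By (B), $\mathfrak q$ has a simple ideal of rank at least two. This ideal acts trivially on $Fx$, so it is an ideal of the isotropy algebra of $x$. Thus (C) applies. The module $(\mathfrak{so}(10),\mathbb C^{16})$ is excluded by the last sentence of (B). So $(\mathfrak s,W)$ is in (4). In particular, $\mathfrak s$ is transitive, $\dim W\ge6$, and $F$ is $\mathbb R$ or $\mathbb C$.

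By Lemma 3(a), the algebra $\mathfrak h+\operatorname{Im}F$ is transitive. Its derived algebra is $[\mathfrak h,\mathfrak h]\subsetneq\mathfrak s$, so it is not $\mathfrak{so}(W)$. By (A),
$$\mathfrak h=\mathfrak f\oplus\mathfrak e,\qquad\mathfrak e\subset E.$$
Here $\mathfrak f$ is the unique simple ideal of $\mathfrak h$ of rank at least two, so it does not depend on $W$. The table in (A) shows that $\mathfrak f$ determines $W$ as an $\mathfrak f$-module. Let $\tilde{\mathfrak f}$ be the simple ideal of $\mathfrak k$ that $\pi_{\mathfrak s}$ maps isomorphically onto $\mathfrak f$.

**Step 2. We have $\mathfrak a_{\mathfrak s}\cong W^{\oplus d}$ for some $d$.**

Suppose $W'\subset\mathfrak a_{\mathfrak s}$ is irreducible and not isomorphic to $W$. By Step 1, $W\cong W'$ as $\mathfrak f$-modules, so their dimensions agree. By (4), $\mathfrak s=\mathfrak{so}(8)$, and $W,W'$ are two of its three eight-dimensional modules. The stabilizer of a nonzero vector of $W'$ acts on $W$ as $\mathfrak{spin}(7)$, which is transitive. This contradicts Lemma 4.

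**Step 3. No $\mathfrak k$-submodule of $V$ is isomorphic to $\tilde{\mathfrak f}$.**

By (2), $U=(U\cap\mathfrak f)\oplus(U\cap E)\oplus M$, where $M=U\cap\widehat M$. We have $M\neq0$. Otherwise $\mathfrak f\subset\mathfrak s\subset\mathfrak f\oplus E$, and simplicity would give $\mathfrak s=\mathfrak f\subset\mathfrak h$.

Suppose $V=V'\oplus V''$ with $V'\cong\tilde{\mathfrak f}$. Comparing isotypic components gives $M\subset\pi_{\mathfrak s}V''$. Let $Z'\in V'$ correspond to $A\in\mathfrak f$ under $V'\cong\tilde{\mathfrak f}\cong\mathfrak f$. Then $\mathfrak k_{Z'}$ commutes with $A$, and hence with the symmetric operator $A^2$. By Lemma 1(c), $V''$ commutes with $A^2$. Since $A\in\mathfrak s$, so does $\pi_{\mathfrak s}V''$, and hence so does $M$.

By (3), $A^2$ commutes with $\mathfrak f$. It is therefore scalar on $W$, for every $A\in\mathfrak f$. But $\operatorname{rank}\mathfrak f\ge2$, so some nonzero $A$ in a Cartan subalgebra is annihilated by a weight of $W$. For this $A$, the operator $A^2$ is nonzero and singular on $W$, a contradiction.

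By complete reducibility, $\tilde{\mathfrak f}$ is not a constituent of any quotient of $V$ either. In particular $U\cap\mathfrak f=0$, so $M\subset U\subset M\oplus E$.

**Step 4. Determination of $M$.**

For $\mathfrak g_2$, $\mathfrak{spin}(7)$, and $\mathfrak{su}(n)$ with $n\ne4$, the module $\widehat M$ is irreducible, so $M=\widehat M$. For $\mathfrak{su}(4)$, the proper nonzero submodules are $e^{i\theta}\Lambda'_4$. They are conjugate to $\Lambda_4'$ by unit complex scalars.

Let $\mathfrak f=\mathfrak{spin}(9)$. Then $\mathfrak h=\mathfrak f$, $F=\mathbb R$ and $M=\Lambda^3\mathbb R^9$. Let $Z\in M$ be a principal point. Its isotropy algebra $\mathfrak f_Z$ acts trivially on the normal space to the orbit. So, as an $\mathfrak f_Z$-module, $M$ is the sum of $\mathfrak f/\mathfrak f_Z$ and a trivial module. Hence
$$|\operatorname{tr}_M(\operatorname{ad}_A^2)|\le|\operatorname{tr}_{\mathfrak f}(\operatorname{ad}_A^2)|\qquad(A\in\mathfrak f_Z).$$
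These traces are $21$ and $7$ times $\operatorname{tr}_{\mathbb R^9}A^2$, respectively. So $\mathfrak f_Z=0$. Lemma 3(b) now gives $Zx=0$ for all $x\in W$, a contradiction. This case does not occur.

Let $\mathfrak f=\mathfrak{sp}(n)$. Since $\mathrm{Herm}_0$ is absolutely irreducible, $M=\mathrm{Herm}_0\otimes R_L$ for a subspace $L\subset\operatorname{Im}\mathbb H$. Suppose $\dim L\ge2$. After conjugating by a unit quaternion, we may assume $i,j\in L$. With matrix units $e_{ab}$, put
$$Z=S_1R_i+S_2R_j,\qquad S_1=e_{11}-e_{22},\quad S_2=2(e_{12}+e_{21}).$$
Viewed as a map $\operatorname{Im}\mathbb H\to\mathrm{Herm}_0$, the tensor $Z$ has three distinct singular values. So its centralizer in $\mathfrak f\oplus E$ lies in $\mathfrak f$ and commutes with $S_1$ and $S_2$. In particular $F=\mathbb R$, since $\operatorname{Im}F\subset E$ commutes with $Z$. Lemmas 3(b) and 1(b) give $[S_1,Z]=0$. But $[S_1,Z]=[S_1,S_2]R_j\neq0$.

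Thus we may take $L=\mathbb Ri$. Both $\mathfrak e$ and $\operatorname{Im}F$ normalize $M$, so both lie in $\mathbb RR_i$. Hence $\mathfrak e$ is abelian in every case.

**Step 5. The multiplicity $d$.**

Let $\mathfrak f=\mathfrak{su}(n)$. Elements of $M$ are antilinear, so $F=\mathbb R$. Suppose $d\ge2$, and let $Z\in M$ and $0\neq x\in W$. Lemma 3 gives $D\in\mathfrak u(n)$ with $Dx=Zx$ and $D(ix)=Z(ix)$. Then $iZx=-iZx$. So $M=0$, a contradiction.

Let $\mathfrak f=\mathfrak{sp}(n)$ and suppose $d\ge2$. Take $Z=S_1R_i$ and $x=(1,1,0,\dots,0)^t$. The vectors $x$ and $xj$ span orthogonal $F$-lines. By Lemma 3 there are $A\in\mathfrak{sp}(n)$ and $t\in\mathbb R$ such that $B=Z-A-tR_i$ maps both vectors into $x\mathbb H$. But
$$B(xj)-(Bx)j=-2(S_1-t)xk\notin x\mathbb H,$$
a contradiction.

Let $\mathfrak f=\mathfrak g_2$ or $\mathfrak{spin}(7)$. Then $\mathfrak h=\mathfrak f$ and $F=\mathbb R$. The algebra $\mathfrak f$ is the stabilizer in $\mathfrak{so}(W)$ of an exterior form $\omega$ of degree $m=3$ or $m=4$, respectively. Suppose $d\ge m$. By Lemma 3, any $Z\in M$ agrees on each orthonormal $m$-tuple with some element of $\mathfrak f$. So $Z\cdot\omega$ vanishes on all such tuples, and $Z\in\mathfrak f$. This contradicts $M\ne0$. Hence $d\le m-1$.

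We have shown that $\mathfrak a_{\mathfrak s}$ is a block satisfying (b). Part (c) follows from Schur's lemma. By (c), every other simple ideal of $\mathfrak l$ of rank at least two acts trivially on $\mathfrak a_{\mathfrak s}$. So the blocks of distinct exceptional ideals are orthogonal.

**Step 6. We have $\mathfrak f\subset\mathfrak k$.**

Suppose $\pi_{\mathfrak s'}\tilde{\mathfrak f}\ne0$ for a simple ideal $\mathfrak s'\neq\mathfrak s$ of $\mathfrak l$. Then $\operatorname{rank}\mathfrak s'\ge2$.

If $\mathfrak s'$ is not exceptional, then $\pi_{\mathfrak s'}\tilde{\mathfrak f}$ and $\pi_{\mathfrak s'}V$ are nonzero ideals of $\pi_{\mathfrak s'}\mathfrak k=\mathfrak s'$. So $\mathfrak s'\cong\tilde{\mathfrak f}$ is a quotient of the $\mathfrak k$-module $V$, contrary to Step 3.

If $\mathfrak s'$ is exceptional, take an irreducible $W'\subset\mathfrak a_{\mathfrak s'}$. By Step 1 applied to $\mathfrak s'$, we have $W'\cong W$ as $\tilde{\mathfrak f}$-modules. The two blocks are orthogonal. So $W$ and $W'$ are non-isomorphic irreducible modules over $\mathfrak s\oplus\mathfrak s'$, and this ideal is transitive on the product of their spheres. This contradicts Lemma 4.

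The simple algebra $\tilde{\mathfrak f}$ also projects to zero in the centre of $\mathfrak l$. Hence $\mathfrak f=\pi_{\mathfrak l}\tilde{\mathfrak f}$, which lies in $\mathfrak k$ by (5). ∎

## 6. The remaining ideals and the end of the proof

Let $\mathfrak z$ be the centre of $\mathfrak l$. From now on, let $\mathfrak p$ be the sum of $\mathfrak z$ and all non-exceptional simple ideals of $\mathfrak l$, and let $\mathcal S$ and $P$ refer to this ideal. Put
$$\mathfrak p_0=\{B\in\mathfrak p:[B,\mathcal S]=0\}.$$
This is an ideal containing $\mathfrak z$. So $\mathfrak p=\mathfrak r\oplus\mathfrak p_0$ for a semisimple ideal $\mathfrak r$.

For a simple ideal $\mathfrak s\subset\mathfrak p$, the space $\pi_{\mathfrak s}V$ is nonzero. If $\operatorname{rank}\mathfrak s\ge2$, it is an ideal of $\pi_{\mathfrak s}\mathfrak k=\mathfrak s$, so it equals $\mathfrak s$. If the rank is one, every nonzero element of $\mathfrak s$ is regular. Therefore
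$$V^{\rm reg}=\{Z\in V:\pi_{\mathfrak p}Z\text{ is regular in }\mathfrak p\}$$
is nonempty and Zariski open in $V$.

**Lemma 6.** *For every $Z\in V^{\rm reg}$ there is $D\in\mathfrak k_Z$ with $\pi_{\mathfrak r}D=\pi_{\mathfrak r}Z$.*

*Proof.* The centralizer $\mathfrak c$ of $\pi_{\mathfrak p}Z$ in $\mathfrak p$ is abelian. Decompose $\mathcal S\otimes\mathbb C$ into weight spaces for $\mathfrak c$. The $P(X)$ span $\mathcal S$, so each weight component of $P(X)$ is a nonzero polynomial in $X$. Choose $X$ for which none of these components vanishes, and take $D$ from (GO).

The element $\pi_{\mathfrak p}(Z-D)$ lies in $\mathfrak c$, and it commutes with $P(X)$ by Lemma 2. So every weight vanishes on it, and it lies in $\mathfrak p_0$. ∎

**Lemma 7.** *Let $\mathfrak s$ be a simple ideal of $\mathfrak p_0$. Then $\mathfrak a_{\mathfrak s}$ can be identified with $\mathbb H^n$ so that $\mathfrak s=R_{\operatorname{Im}\mathbb H}$. The centre and all other simple ideals of $\mathfrak l$ act trivially on $\mathfrak a_{\mathfrak s}$.*

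*Proof.* Let $W$ be an irreducible $\mathfrak p$-submodule of $\mathfrak a_{\mathfrak s}$, and put $F=\operatorname{End}_{\mathfrak p}W$. If $\dim_FW\ge2$, the Hermitian operators generate $\operatorname{End}_FW$. Then $\mathfrak s$ would act through the commutative centre of this algebra, which is impossible.

So $\dim_FW=1$. Since $\mathfrak s$ is simple, $F=\mathbb H$, and $\mathfrak s$ maps isomorphically onto the skew part $\mathfrak{sp}(1)$ of $\operatorname{End}_FW$. The complement of $\mathfrak s$ in $\mathfrak p$ also maps into this $\mathfrak{sp}(1)$ and commutes with it, so it acts trivially. This gives the identification, and the last assertion for ideals contained in $\mathfrak p$.

By Proposition 5(c), $\mathfrak s$ could act nontrivially on the block of an exceptional ideal only through $1\otimes\mathfrak{so}(3)$. That would give a three-dimensional irreducible $\mathfrak s$-submodule of $\mathfrak a$, and there is none. So $\mathfrak a_{\mathfrak s}$ is orthogonal to all such blocks. ∎

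We now recover the data of the Theorem.

**The decomposition of $\mathfrak a$.** Take as the $\mathfrak a_b$ the spaces $\mathfrak a_{\mathfrak s}$ from Proposition 5 and Lemma 7, and write $\mathfrak s_b$ for the corresponding ideals. These spaces are mutually orthogonal. Let $\mathfrak a_0$ be the orthogonal complement of their sum.

Let $\mathfrak t$ be the restriction of $\mathfrak z$ to the sum of $\mathfrak a_0$ and the blocks of types G and Spin. By Proposition 5(c) and Lemma 7, $\mathfrak r\oplus\mathfrak t$ is a subalgebra as in item 2 of the construction, and
$$\mathfrak z\subset\mathfrak t\oplus\bigoplus_{\mathfrak s_b\text{ exceptional}}E_b.\tag{6}$$

**The homomorphisms $\varphi_b$.** Lemma 6 gives $\pi_{\mathfrak r}V\subset\pi_{\mathfrak r}\mathfrak k$. Since $\pi_{\mathfrak r}V$ generates $\mathfrak r$, we get $\pi_{\mathfrak r}\mathfrak k=\mathfrak r$. Then $\pi_{\mathfrak r}V$ is an ideal generating $\mathfrak r$, so $\pi_{\mathfrak r}V=\mathfrak r$.

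By (5), we can write $\mathfrak k\cap\mathfrak l=\tilde{\mathfrak r}\oplus\mathfrak k_0$ as a sum of ideals, where $\pi_{\mathfrak r}$ kills $\mathfrak k_0$ and maps $\tilde{\mathfrak r}$ isomorphically onto $\mathfrak r$. If $\mathfrak s_b$ is exceptional, then $\tilde{\mathfrak r}$ commutes with $\mathfrak f_b\subset\mathfrak k_0$. By Proposition 5(a), $\pi_{\mathfrak s_b}\tilde{\mathfrak r}$ is abelian, and hence zero. Likewise $\pi_{\mathfrak z}\tilde{\mathfrak r}=0$. Thus
$$\tilde{\mathfrak r}=\Big\{\tilde A=A+\sum_{\mathfrak s_b\subset\mathfrak p_0}\varphi_b(A):A\in\mathfrak r\Big\}$$
for homomorphisms $\varphi_b:\mathfrak r\to\mathfrak s_b\cong\mathfrak{sp}(1)$. Each $\varphi_b$ is zero or surjective. Give $\mathfrak a_b$ type Q in the first case and type T in the second.

**The constants $c_b$.** Let $b$ have type T. The algebra $\pi_{\mathfrak s_b}\mathfrak k_0$ commutes with $\pi_{\mathfrak s_b}\tilde{\mathfrak r}=\mathfrak s_b$, so it is zero. Hence $\pi_{\mathfrak s_b}D=\varphi_b(\pi_{\mathfrak r}D)$ for all $D\in\mathfrak k$.

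Consider the linear maps $\alpha=\varphi_b\pi_{\mathfrak r}$ and $\beta=\pi_{\mathfrak s_b}$ from $V$ to $\mathfrak s_b$. The map $\alpha$ is onto and $\beta\ne0$. Project the equation $[D,Z]=0$ of Lemma 6 to $\mathfrak s_b$. This gives $[\alpha Z,\beta Z]=0$ on $V^{\rm reg}$, and hence on $V$. Polarizing,
$$[\alpha Z,\beta Z']+[\alpha Z',\beta Z]=0.$$
If $\alpha Z'=0$, then $\beta Z'$ is central in $\mathfrak s_b$, and so is zero. Therefore $\beta=C\alpha$ for a linear map $C$ of $\mathfrak{sp}(1)$ with $[u,Cu]=0$ for all $u$. Every nonzero vector is then an eigenvector of $C$. So $\beta=c_b\alpha$ with $c_b\ne0$.

**The space $V$.** If $\mathfrak s_b$ is exceptional, Proposition 5(a),(b) give
$$M_b=[\mathfrak f_b,\pi_{\mathfrak s_b}V]=[\mathfrak f_b,V]\subset V.$$
Decompose $Z\in V$ along the ideals of $\mathfrak l$. By Proposition 5(b), formula (6) and the preceding paragraph,
$$Z=\tau(\pi_{\mathfrak r}Z)+\sum_bZ_b+Z_0,\qquad Z_b\in M_b,\quad Z_0\in\mathfrak t\oplus\bigoplus_bE_b.$$
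For $A\in\mathfrak r$ it follows that $\tau([A,\pi_{\mathfrak r}Z])=[\tilde A,Z]\in V$. Since $\pi_{\mathfrak r}V=\mathfrak r=[\mathfrak r,\mathfrak r]$, we obtain $\tau(\mathfrak r)\subset V$. Thus (1) holds with $V_0=V\cap(\mathfrak t\oplus\bigoplus E_b)$.

**The inner product.** The inner product on $V$ is invariant under $\tilde{\mathfrak r}\oplus\bigoplus_{\mathfrak s_b\text{ exceptional}}\mathfrak f_b\subset\mathfrak k$. No two summands of (1) have a common irreducible constituent for this algebra. So they are orthogonal, and the inner product is admissible. The Theorem is proved. ∎

## 7. The corollaries and the case of graphs

*Proof of Corollary 1.* The stated conditions are sufficient by Gordon's criterion. Conversely, suppose $V$ is a subalgebra with an ad-invariant inner product.

If $M_b\neq0$, then $\mathfrak f_b\subset V$ by (3). This is impossible, since $\mathfrak f_b$ is orthogonal to $V$ for the trace form. So only types Q and T occur. Next, the elements
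$$[\tau A,\tau A']=[A,A']+\sum c_b^2\varphi_b([A,A'])$$
all lie in $V$ only if $c_b^2=c_b$, that is, $c_b=1$. Finally, $[V_0,V_0]\subset V\cap\bigoplus E_b\subset V_0$. ∎

*Proof of Corollary 2.* The elements of $V$ correspond to the forms $\xi([\cdot,\cdot])$ with $\xi\in\mathfrak n^*$, so the hypothesis does not involve the metric.

We claim that a nonzero restriction of $Z\in V$ to a block has rank greater than two.

* In types Q, T and Sp, diagonalize $S$ as in Section 3. The restriction acts on each coordinate by a right multiplication, so its rank is divisible by four.
* In types SU and SU′ it is $x\mapsto A\bar x+tix$, and $A\bar x\perp ix$. It is invertible if $t\ne0$, and its rank is divisible by four if $t=0$.
* In types G and Spin it is $Z'\otimes1+1\otimes B$, and it commutes with a subalgebra $\mathfrak{su}(m)$ as in Section 3. If its rank is at most two, its image is a trivial $\mathfrak{su}(m)$-module. It then vanishes on $\mathbb C^m\otimes\mathbb R^d$, which forces $Z'=0$ and $B=0$.

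So if $V$ is spanned by operators of rank two, it vanishes on every block. Then $V=\mathfrak r\oplus V_0$ with $V_0\subset\mathfrak t$, and the metric is naturally reductive.

For a graph, choose the vertex generators $e_i$ in $\mathfrak a$, and let $u_i\in\mathfrak a$ be the dual basis. Then $V$ is spanned by the rank-two operators $u_i\wedge u_j$, where $ij$ runs over the edges. ∎

To recover the rest of [N], suppose that the metric on a graph algebra is GO. By Corollary 2, $V$ is a subalgebra. With $(u\wedge v)x=\langle u,x\rangle v-\langle v,x\rangle u$, we have
$$[u\wedge v,w\wedge y]=\langle u,w\rangle v\wedge y-\langle v,w\rangle u\wedge y+\langle u,y\rangle w\wedge v-\langle v,y\rangle w\wedge u.$$
For distinct edges $ij$ and $jk$, the coefficient of $u_i\wedge u_k$ in the bracket is $-|u_j|^2\ne0$. So $ik$ is an edge, and every component of the graph is complete. For two edges in different components, all four inner products must vanish.

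Hence $V=\bigoplus_\mu\mathfrak{so}(\mathfrak a_\mu)$ for mutually orthogonal subspaces $\mathfrak a_\mu$, with an ad-invariant inner product. These are exactly the semi-standard metrics of [N]. They are naturally reductive by Gordon's criterion.

## References

[B] A. L. Besse, *Einstein Manifolds*, Springer, 1987.

[G] C. S. Gordon, Homogeneous Riemannian manifolds whose geodesics are orbits, in *Topics in Geometry: In Memory of Joseph D'Atri*, Birkhäuser, 1996, 155–174.

[HH] W.-C. Hsiang, W.-Y. Hsiang, Differentiable actions of compact connected classical groups: II, *Ann. of Math.* 92 (1970), 189–223.

[L] J. Lauret, Modified H-type groups and symmetric-like Riemannian spaces, *Differential Geom. Appl.* 10 (1999), 121–143.

[N] Y. Nikolayevsky, Geodesic orbit and naturally reductive nilmanifolds associated with graphs, arXiv:1810.07920.

[NZ] Y. Nikolayevsky, W. Ziller, Non-singular geodesic orbit nilmanifolds, arXiv:2504.12391.

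[Nk] Yu. G. Nikonorov, On geodesic orbit nilmanifolds, arXiv:2402.17548.

[O] A. L. Onishchik, Inclusion relations among transitive compact transformation groups, *Trudy Moskov. Mat. Obshch.* 11 (1962), 199–242.

[R] C. Riehm, Explicit spin representations and Lie algebras of Heisenberg type, *J. London Math. Soc.* (2) 29 (1984), 49–62.

[S] S. Solomon, Orthogonal linear group-subgroup pairs with the same invariants, arXiv:math/0503309.

[T] H. Tamaru, Two-step nilpotent Lie groups and homogeneous fiber bundles, *Ann. Global Anal. Geom.* 24 (2003), 53–66.

[V] E. B. Vinberg, Commutative homogeneous spaces and co-isotropic symplectic actions, *Russian Math. Surveys* 56 (2001), 1–60.

[Y] O. Yakimova, Principal Gelfand pairs, arXiv:math/0403419.
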